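\documentclass[leqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,url}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Xin}{X^{\mathrm{in}}}
\newcommand{\Xout}{X^{\mathrm{out}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Simple regular rings]{Simple von Neumann regular rings\\ of every stable rank}
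\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 16E50, 19B10. Secondary: 16D30, 16D70, 16G20, 18E10, 20M14.}
\keywords{simple von Neumann regular ring; unit-regular ring; direct finiteness; stable rank; refinement monoid.}

\begin{abstract}
For every integer $n\geq 2$ we construct a simple, stably finite, von Neumann regular ring of stable rank $n$. Thus a directly finite simple regular ring need not be unit-regular, and the stable rank of a regular ring need not be $1$, $2$ or $\infty$.

We also show that every countable simple conical commutative monoid can be mapped into the monoid of finitely generated projective modules over a simple regular ring, in such a way that no new inequalities arise. In particular, a simple regular ring can be directly finite without being stably finite.

The rings are obtained by freely adjoining complements in an abelian category, and then passing to direct limits. The free construction is controlled using Brouwer's fixed point theorem.
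\end{abstract}
\maketitle

\section{Background}\label{S.bkgd}

A ring $R$ (associative, with $1$) is {\em regular}, in the sense of von Neumann, if every $x\in R$ has an inner inverse, that is, an element $y$ with $xyx=x$. It is {\em unit-regular} if $y$ can always be taken invertible. A ring $R$ is {\em directly finite} if $xy=1$ implies $yx=1$, and {\em stably finite} if all the matrix rings $M_n(R)$ are directly finite. Its {\em stable rank} is the least $n\geq1$ such that whenever $a_1R+\dots+a_nR+bR=R$, there exist $y_i$ with $\sum(a_i+by_i)R=R$; it is $\infty$ if there is no such $n$. A regular ring is unit-regular if and only if it has stable rank $1$, and it is then stably finite \cite[Chapters~4 and~5]{KG}.

This note answers the following three questions in the negative.
\begin{gather}
\text{Is every directly finite simple regular ring unit-regular?}\label{d.Q1}\\
\text{Is the stable rank of a regular ring always $1$, $2$ or $\infty$?}\label{d.Q2}\\
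\text{Is every directly finite simple regular ring stably finite?}\label{d.Q3}
\end{gather}
Question~\eqref{d.Q1} is Open Problem~3 of Goodearl's book \cite{KG}, and \eqref{d.Q3} is the simple case of Open Problem~1. For \eqref{d.Q2}, see \cite{AGOP}.

Here is some of what was known. Bergman found directly finite regular rings that are not unit-regular \cite[Chapter~5]{KG}, and Menal and Moncasi \cite{MM} studied regular rings of stable rank $2$; these examples are not simple. The answer to \eqref{d.Q1} is positive under O'Meara's condition of weak comparability \cite{OM}, and also for stably finite algebras over uncountable fields \cite{GM}. Ara, Goodearl, O'Meara and Pardo \cite{AGOP} showed that all three answers are positive for {\em separative} regular rings, those whose finitely generated projective modules satisfy $P\oplus P\cong P\oplus Q\cong Q\oplus Q\Rightarrow P\cong Q$. So the rings we seek cannot be separative, and in particular cannot come from the realization theorems of \cite{ABCPV}. Simple $C^*$-algebras of every stable rank were constructed by Villadsen \cite{JV}, and one containing a finite and an infinite projection by R{\o}rdam \cite{MR}; but those are not regular rings.

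\begin{theorem}\label{T.sr}
For every integer $n\geq 2$ there is a countable, simple, stably finite regular ring of stable rank $n$.
\end{theorem}

This settles \eqref{d.Q1} and \eqref{d.Q2}. It also shows that a regular ring all of whose homomorphic images are directly finite need not be unit-regular.

To state the second result, write $p\leq q$, for elements of a commutative monoid $M$, if $p+r=q$ for some $r\in M$. One calls $M$ {\em conical} if $p+q=0$ implies $p=q=0$. A nonzero conical monoid is {\em simple} if for all $p$ and all $q\neq0$ there is a $k$ with $p\leq kq$. The monoid $V(R)$ of isomorphism classes of finitely generated projective right modules over a simple ring $R$ has both properties.

\begin{theorem}\label{T.embed}
Let $M$ be a countable simple conical commutative monoid, and $u$ a nonzero element of $M$. Then there exist a countable simple regular ring $R$ and a homomorphism $\iota:M\to V(R)$ with $\iota(u)=[R]$, such that for all $p,q\in M$,
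\[ \iota(p)\leq\iota(q)\ \iff\ p\leq q. \]
\end{theorem}

\begin{corollary}\label{C.finite}
For every $n\geq1$ there is a simple regular ring $R$ such that $M_n(R)$ is directly finite but $M_{n+1}(R)$ is not. Such a ring is neither stably finite nor purely infinite.
\end{corollary}

\begin{proof}
Take $M=\langle u\mid (n+1)u=(n+2)u\rangle$. Then $R^{n+1}\cong R^{n+2}$, while $R^{n+1}$ is not isomorphic to a direct summand of $R^n$. If $R^n\oplus P\cong R^n$ with $P\neq0$, then $R^n\oplus P^k\cong R^n$ for all $k$. By simplicity $R$ is a direct summand of some $P^k$, a contradiction.
\end{proof}

Bergman suggested in \cite{GB_univ} and \cite[\S8]{GB_strong} that one start with an algebra having a badly behaved monoid of projectives, such as those of \cite{GB_coprod}, and repeatedly adjoin universal inner inverses. The difficulty he met was in keeping track of the projective modules. In \S\ref{S.B} we adopt a variant of that plan, adjoining complements to subobjects in an abelian category, and in \S\S\ref{S.asym}--\ref{S.fixed} we obtain the control that is needed. That construction does nothing to ensure simplicity, or to bound the stable rank. These are achieved in \S\S\ref{S.insert}--\ref{S.sr}.

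\section{The category $\cB$}\label{S.B}

Let $M$ be a commutative monoid, presented by a set $I$ of generators and a set of relations $a=a'$. Here $a$ and $a'$ are {\em words}, i.e., elements of the free commutative monoid $\N^{(I)}$. We shall assume that
\begin{equation}\label{d.pres}
\text{in each relation, $a$ and $a'$ are nonzero and have no generator in common.}
\end{equation}
Every conical monoid has such a presentation, with all generators nonzero in $M$. To get one, use the nonzero elements as generators, and then replace each relation $a=a'$ by $a=z$ and $a'=z$, with $z$ a new generator. The point of \eqref{d.pres} is that
\begin{equation}\label{d.multiple}
\text{two words that differ by an integer multiple of one $a-a'$ are equal in $M$.}
\end{equation}
Indeed, such words have the forms $c+ka$ and $c+ka'$ for some word $c$ and some $k\geq0$.

We shall use quivers whose vertex set is the disjoint union of $I$ and another set $J$, whose members we call {\em slots}. Every arrow will go from a generator to a slot, and only finitely many will end at each slot. Let $\cK$ be the category of complex representations of finite total dimension. An object $X\in\cK$ consists of spaces $X_v$ $(v\in I)$ and $X_i$ $(i\in J)$, and a map $f_e:X_v\to X_i$ for each arrow $e:v\to i$.

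Call $X$ {\em pure} if all $X_i$ are zero, and write $E^a$ for the pure object with dimension vector $a\in\N^{(I)}$. For a slot $i$, let $b_i$ be the sum of the sources of the arrows into $i$, and put $B_i=E^{b_i}$. Thus $B_i$ has one coordinate for each of those arrows. Let $G_i$ be the representation obtained from $B_i$ by putting $\C$ at $i$ and letting each arrow into $i$ act as its coordinate functional. There is an evident morphism $G_i\to B_i$.

We now build the quiver in countably many stages. Each slot $i$ will come with one or two morphisms $\beta:X_\beta\to B_i$, called its {\em walls}. We intend $G_i$ to become a complement to the image of each wall.

At stage $0$ we create, for each relation $a=a'$, a {\em double} slot $i$ with $b_i=a+a'$. Its walls are the inclusions of $E^a$ and $E^{a'}$. At stage $k+1$ we consider all words $b$ and all morphisms $\beta:X\to E^b$ of representations of the quiver built so far, up to isomorphism over $E^b$. For each we create a {\em single} slot $i$, with $b_i=b$ and with $\beta$ as its only wall. From now on, $\cK$ refers to the union of these quivers.

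Let $\cA$ be the category of finitely presented contravariant additive functors from $\cK$ to abelian groups \cite{MA}. We recall that $\cA$ is abelian, and that the Yoneda embedding $\cK\to\cA$, which we treat as an inclusion, is left exact and takes objects to projective objects. Each $F\in\cA$ has a resolution
\begin{equation}\label{d.res}
0\to X^{[2]}\xrightarrow{\ \partial_2\ }X^{[1]}\xrightarrow{\ \partial_1\ }X^{[0]}\to F\to0,
\end{equation}
where the $X^{[k]}$ lie in $\cK$, and $\partial_2$ is a kernel of $\partial_1$ in $\cK$. Cokernels in $\cA$ generally differ from those in $\cK$.

For a wall $\beta$ at $i$, let $K_\beta$ and $K'_\beta$ be the kernel and cokernel of $G_i\to\coker\beta$, everything being computed in $\cA$. Put $X^\circ_\beta=\ker\beta$, and let $Y_\beta$ be the pullback of $X_\beta\to B_i\leftarrow G_i$. Concretely, $Y_\beta$ is obtained from $X_\beta$ by putting $\C$ at $i$ and letting the arrows into $i$ act by the coordinates of $\beta$. We have resolutions
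\begin{equation}\label{d.Kres}
0\to0\to X^\circ_\beta\to Y_\beta\to K_\beta\to0,\qquad
0\to Y_\beta\to X_\beta\oplus G_i\to B_i\to K'_\beta\to0.
\end{equation}
Let $\cN$ be the Serre subcategory generated by all the $K_\beta$ and $K'_\beta$. Its objects are those having a finite filtration whose factors are subquotients of these generators. Finally, let $\cB=\cA/\cN$ be the quotient category \cite{PG}.

\begin{lemma}\label{L.split}
Every short exact sequence in $\cB$ splits. Hence the endomorphism ring of every object of $\cB$ is regular. Moreover, $E^p\cong E^q$ in $\cB$ whenever $p=q$ in $M$.
\end{lemma}

\begin{proof}
In $\cB$ the maps $G_i\to\coker\beta$ are isomorphisms. So $G_i$ is a subobject of $B_i$ complementary to the image of each wall at $i$. For a double slot this gives $E^a\cong G_i\cong E^{a'}$. Every subobject in $\cB$ of a pure object comes from a subobject in $\cA$, and so is the image of a wall. It is therefore a direct summand.

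For $X\in\cK$, put $\overline X=\bigoplus_vX_v\otimes E^v$. The arrows into $i$ together give a morphism $f_i:\overline X\to X_i\otimes B_i$, and there is an exact sequence
\begin{equation}\label{d.copres}
0\to X\to\overline X\oplus\textstyle\bigoplus_iX_i\otimes G_i\to\bigoplus_iX_i\otimes B_i.
\end{equation}
So in $\cB$ every $X$ embeds in a pure object. Hence every object of $\cB$ is a subquotient of a pure object, and so a direct summand of one, and its subobjects are again direct summands.
\end{proof}

Let $\cC$ be any $\C$-linear abelian category in which short exact sequences split. Exact $\C$-linear functors $N:\cB\to\cC$ can be described as follows. Such a functor gives objects $N_v=N(E^v)$ and subobjects $N_i=N(G_i)\subseteq N(B_i)$, and by \eqref{d.copres},
\begin{equation}\label{d.model}
N(X)\ =\ \textstyle\bigcap_i\,f_i^{-1}(X_i\otimes N_i)\ \subseteq\ \bigoplus_vX_v\otimes N_v\qquad(X\in\cK).
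\end{equation}
Conversely, given any $N_v$ and $N_i$, formula \eqref{d.model} defines a left exact functor on $\cK$. Its right exact extension to $\cA$ keeps the resolutions \eqref{d.res} exact, and so is exact. It factors through $\cB$ provided that each $N_i$ is a complement to $\im N(\beta)$ for every wall $\beta$ at $i$.

Write $N^a$ for the direct sum of copies of the $N_v$ specified by a word $a$. If $N^a\cong N^{a'}$ for each relation, then suitable $N_i$ can be chosen stage by stage, using graphs of isomorphisms at the double slots. So every such family $(N_v)$ comes from an exact functor on $\cB$.

We want to show that $E^p$ embeds in $E^q$ in $\cB$ only if $p\leq q$ in $M$. This takes the next three sections.

\section{Asymptotic embeddings}\label{S.asym}

It is familiar that the middle term of a short exact sequence of representations degenerates to the direct sum of the end terms (cf.\ \cite{CR}). We need to keep track of the maps that effect the degeneration. Give all our finite-dimensional spaces inner products. The choice does not affect the following notions.

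\begin{definition}\label{D.asym}
For $X,Y\in\cK$, an {\em asymptotic embedding} $\varphi:X\to Y$ consists of injective linear maps $\varphi_t$ $(0<t\leq1)$ from the space of $X$ to that of $Y$ at each vertex, such that for some constant $C$,
\[ |f_e\varphi_tx-\varphi_tf_ex|\ \leq\ Ct\,|\varphi_tx|\qquad\text{for all $t$, all arrows $e:v\to i$, and all $x\in X_v$.} \]
A {\em homotopy} is a family $\varphi^\tau$ $(0\leq\tau\leq1)$ of asymptotic embeddings with a common $C$, such that $\varphi^\tau_t$ is continuous in $\tau$ for each $t$. We call two asymptotic embeddings $\varphi$, $\varphi'$ {\em equivalent} if for some $T,T'\in\cK$, the sums $\varphi\oplus1_T$ and $\varphi'\oplus1_{T'}$ become homotopic after their domains and codomains are identified by suitable isomorphisms in $\cK$.
\end{definition}

This is an equivalence relation, and respects direct sums.

\begin{lemma}\label{L.homotopy}
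Suppose $E^p$ embeds in $E^q$ in $\cB$. Then there exist a finite set $J_0$ of slots, an integer $m\geq1$, an object $T\in\cK$, and a homotopy $\varphi^\tau:\Xin\to\Xout$, where
\begin{equation}\label{d.inout}
\begin{split}
\Xin&=T\oplus\textstyle\bigoplus_{i\in J_0}\bigoplus_{\beta\text{ at }i}\,(X_\beta\oplus X_\beta^\circ\oplus G_i)^m,\\
\Xout&=T\oplus\textstyle\bigoplus_{i\in J_0}\bigoplus_{\beta\text{ at }i}\,(Y_\beta\oplus Y_\beta\oplus B_i)^m\ \oplus\ E^q,
\end{split}
\end{equation}
with the following properties.

\textup{(i)} $\varphi^0$ is the identity on $T$, and takes the summand indexed by each $\beta$ into the summand indexed by the same $\beta$.

\textup{(ii)} There is a decomposition $\Xout=X'\oplus X''$ in $\cK$, with $X''\cong E^p$, such that $\varphi^1$ takes values in $X'$.
\end{lemma}

\begin{proof}
Given a resolution \eqref{d.res}, choose at each vertex a linear left inverse $r$ of $\partial_2$, and put
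\[ \varphi_t=(t\,r,\ \partial_1):\ X^{[1]}\to X^{[2]}\oplus X^{[0]}. \]
These maps are injective. Since $f_er-rf_e$ vanishes on $\im\partial_2=\ker\partial_1$, its value at $x$ is bounded by a constant times $|\partial_1x|$. So $\varphi$ is an asymptotic embedding. The possible $r$ form a convex set, so the homotopy class of $\varphi$ does not depend on $r$.

I claim that its equivalence class depends only on $F$. Indeed, $\cK$ is a Krull--Schmidt category, so each resolution of $F$ is the direct sum of a minimal one, unique up to isomorphism, and of complexes $T\xrightarrow{1}T$ in adjacent degrees. The latter contribute $1_T$ or $t\cdot1_T$, and these are homotopic.

Next, take an exact sequence $0\to F'\to F\to F''\to0$ in $\cA$. The horseshoe lemma gives a resolution of $F$ whose differentials are block triangular, with resolutions of $F'$ and $F''$ on the diagonal. Multiply the off-diagonal blocks by $\tau\in[0,1]$. We get a continuous family of left exact sequences in $\cK$, so the ranks of their maps are constant. Hence $r$ can be chosen continuously in $\tau$, and $C$ uniformly. Thus $F$ and $F'\oplus F''$ give equivalent asymptotic embeddings. Let $\sim$ be the equivalence relation on objects of $\cA$ generated by $F\sim F'\oplus F''$ for all such sequences. It respects direct sums.

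A monomorphism $E^p\to E^q$ in $\cB$ is represented by a morphism $\psi:P\to E^q/Q$ in $\cA$, where $P\subseteq E^p$, and $E^p/P$, $Q$ and $\ker\psi$ lie in $\cN$. So $E^p\sim L\oplus\im\psi$ with $L\in\cN$, and $E^q\sim\im\psi\oplus F_1$ for some $F_1$. By the description of $\cN$, there are $F_2$, $J_0$ and $m$ with $L\oplus F_2\sim\bigoplus(K_\beta\oplus K'_\beta)^m$, the sum being over all walls at slots in $J_0$. Hence
\[ E^q\oplus\textstyle\bigoplus(K_\beta\oplus K'_\beta)^m\ \sim\ E^p\oplus F_1\oplus F_2. \]
Resolve both sides summand by summand, using \eqref{d.Kres}, and the trivial resolutions of $E^q$ and $E^p$. The resulting asymptotic embeddings are equivalent, and this is the assertion.
\end{proof}

We shall extract numbers from this homotopy. Let $X\in\cK$, let $\nu=(\nu_i)_{i\in J}$ be a family of subspaces $\nu_i\subseteq X_i$, and let $\delta\geq0$. Define a word $d^\delta_X(\nu)$ by letting its $v$-component be the largest dimension of a subspace of $X_v$ on which
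\[ \textstyle\sum_{e:v\to i}\dist(f_ex,\nu_i)^2\ \leq\ \delta^2|x|^2. \]
This is the number of eigenvalues $\leq\delta^2$ of the Hermitian form on the left. So $d^\delta$ is additive on orthogonal direct sums of pairs $(X,\nu)$. Inequalities between such words will be meant componentwise.

Measure the distance between two subspaces by the norm of the difference of their orthogonal projections. The following facts are immediate.
\begin{gather}
d_X^\delta(\nu)\leq d_X^{\delta+C\gamma}(\nu')\quad\text{if all }\dist(\nu_i,\nu'_i)\leq\gamma,\text{ where $C$ depends only on $X$},\label{d.move}\\
d_X^\delta(\nu)\leq d_X^{\|h\|\|h^{-1}\|\delta}(h\nu)\quad\text{for every automorphism $h$ of $X$}.\label{d.aut}
\end{gather}
In the situation of Lemma~\ref{L.homotopy}, there is also a constant $C$ such that for all $t$, $\tau$ and $\nu$,
\begin{equation}\label{d.start}
d^0_{\Xin}(\nu)\leq d^{Ct}_{\Xout}(\varphi_t^\tau\nu),\qquad
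d^0_{\Xin}(\nu)+p\leq d^{Ct}_{\Xout}(\varphi_t^1\nu).
\end{equation}
For the first inequality, use the image under $\varphi_t^\tau$ of the subspace counted on the left. For the second, add $X''_v$ to that image.

\section{Three lemmas on Hermitian operators}\label{S.herm}

We would like to apply \eqref{d.start} to subspaces that return nearly to themselves, so that the contribution of the unknown object $T$ cancels. To find these by a fixed point theorem, we replace Grassmannians by convex sets.

For a finite-dimensional inner product space $W$, let $\cH(W)$ be the compact convex set of Hermitian operators with spectrum in $[0,1]$. For $H\in\cH(W)$, let $H[\theta]$ be the span of the eigenvectors with eigenvalues greater than $\theta$. Fix $\eta>0$, and say that $\theta$ is {\em clear of} $H$ if its distance from the spectrum of $H$ is at least $\eta$.

\begin{lemma}\label{L.unitary}
Let $\mathcal G\subseteq\GL(W)$ be compact, and $\gamma>0$. There is a unitary operator $u=u(g,H)$, depending continuously on $(g,H)\in\mathcal G\times\cH(W)$, such that
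\[ \dist(u\,H[\theta],\ g\,H[\theta])\leq\gamma\qquad\text{whenever $\theta$ is clear of $H$.} \]
If $g$ and $H$ respect an orthogonal decomposition of $W$, so does $u$.
\end{lemma}

\begin{proof}
Let $u$ be the unitary factor in the polar decomposition of $g\exp(NH)$, with $N$ large. It is also that of $A=g\exp(N(H-\theta))$. As $N\to\infty$, the least expansion factor of $A$ on $H[\theta]$ tends to infinity, and the norm of $A$ on $H[\theta]^\perp$ tends to zero, uniformly in $g$, $H$ and $\theta$. Let $U$ be the span of the eigenvectors of $A^*A$ for its $\dim H[\theta]$ largest eigenvalues. Then $A$ is large on $U$ and small on $U^\perp$. The second fact forces $U^\perp$ to be near $H[\theta]^\perp$, so $U$ is near $H[\theta]$. By the first, a unit vector of $uU=AU$ has the form $Ax$ with $|x|\leq1$, and so is near $A\,H[\theta]=g\,H[\theta]$.
\end{proof}

The next lemma separates a subspace of $W\oplus O$ from $O$, with the help of a spare copy of $W$. The map used does not touch the original copy.

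\begin{lemma}\label{L.swap}
Let $W$ and $O$ be finite-dimensional inner product spaces, and $\gamma>0$. There are continuous maps
\[ \rho:\cH(W\oplus O)\to\cH(W),\qquad s:\cH(W\oplus O)\to\GL(W\oplus O) \]
with the following property. If $\theta$ is clear of $K$ and of $\rho(K)$, then the automorphism $(w,w',o)\mapsto(w,\,s(K)(w',o))$ of $W\oplus(W\oplus O)$ takes
\[ \{(w,w',o)\mid(w,o)\in K[\theta],\ w'\in\rho(K)[\theta]\} \]
to within $\gamma$ of $\rho(K)[\theta]\oplus K[\theta]$. If $KW\subseteq W$, then $\rho(K)=K|_W$.
\end{lemma}

\begin{proof}
Take $N$ large, and put $\kappa=\exp(-N\eta)$. Define $\rho(K)$ by requiring that $\exp(-2N\rho(K))$ be the compression of $\exp(-2NK)$ to $W$. Let $\Pi$ be the projection onto $W$ that is orthogonal for the norm $|\exp(-NK)x|$, and put
\[ s(K)(w',o)\ =\ w'+\kappa^{-1}(o-\Pi o). \]
Note that $o-\Pi o=x-\Pi x$ for every $x=(w,o)$.

Write $U=K[\theta]$, $\nu=\rho(K)[\theta]$, and $Q(x)=|\exp(-N(K-\theta))x|$. Then $Q(x)\leq\kappa|x|$ on $U$, while $\dist(x,U)\leq\kappa Q(x)$ for all $x$. On $W$, the same two statements hold with $\nu$ in place of $U$. Since $Q(\Pi x)\leq Q(x)$, we get
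\[ \dist(w,U)\leq\kappa^2|w|\quad(w\in\nu),\qquad\dist(\Pi x,\nu)\leq\kappa^2|x|\quad(x\in U). \]

For $x=(w,o)\in U$ with $|x|\leq1$, let $c$ denote the point of $\nu$ nearest to $\Pi x$. The image of $(\kappa w,c,\kappa o)$ is $(\kappa w,\ x+c-\Pi x)$, which is within $2\kappa$ of $(0,x)$. Now let $w_0\in\nu$ be a unit vector, and take for $x$ the point of $U$ nearest to it. The image of $(w,\,\kappa^{-1}(c-w_0),\,o)$ is
\[ \bigl(w,\ \kappa^{-1}(c-\Pi x)+\kappa^{-1}(x-w_0)\bigr), \]
which is within $3\kappa$ of $(w_0,0)$. So every unit vector of $\nu\oplus U$ is within $5\kappa$ of the image subspace. The two subspaces have the same dimension, so their distance is at most $5\kappa$.
\end{proof}

Lastly, we must pass from approximate kernels back to exact ones. Let $W_1,\dots,W_n$ be given, and put $\cH=\prod\cH(W_i)$. For tuples $H\in\cH$ and $\theta=(\theta_1,\dots,\theta_n)$, we understand $H[\theta]$ and ``clear'' coordinatewise. Suppose $Z\in\cK$, and suppose that to each tuple $\nu$ of subspaces $\nu_i\subseteq W_i$ we have assigned a family $\tilde\nu$ of subspaces of the $Z_j$, continuously and semialgebraically. Put $D^\delta(\nu)=d_Z^\delta(\tilde\nu)$.

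\begin{lemma}\label{L.collapse}
For every finite set $\Theta$ of real numbers, there exist $\delta>0$ and a continuous map $\omega:\cH\to\prod\GL(W_i)$ such that
\[ D^\delta(H[\theta])\ \leq\ D^0(\omega(H)\,H[\theta])\qquad\text{whenever $\theta\in\Theta^n$ is clear of $H$.} \]
\end{lemma}

\begin{proof}
For $\theta\in\Theta^n$, $v\in I$ and $k\geq0$, let $\Sigma(\theta,v,k)$ be the set of $H$ such that $\theta$ is clear of $H$ and $D^0(H[\theta])_v\geq k$. These sets are compact and semialgebraic, and there are only finitely many of them. So $\cH$ has an arbitrarily fine triangulation in which they are all subcomplexes \cite[Theorem~9.2.1]{BCR}.

Define $r:\cH\to\cH$ by replacing each barycentric coordinate $y$ by $\max(0,y-y_0)$, where $y_0=1/(2+\dim\cH)$, and rescaling so that the sum is $1$. This map is continuous and preserves each closed simplex. It takes a neighborhood of each point into the smallest closed simplex containing that point. Hence it takes a neighborhood of each $\Sigma(\theta,v,k)$ into that set.

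For small $\delta$ we then have $D^\delta(H[\theta])\leq D^0(r(H)[\theta])$ whenever $\theta$ is clear of $H$. Otherwise there would be $\theta$, $v$, $k$, and sequences $H^{(l)}\to H$ and $\delta_l\to0$, with $\theta$ clear of $H^{(l)}$, with $D^{\delta_l}(H^{(l)}[\theta])_v\geq k$, and with $r(H^{(l)})\notin\Sigma(\theta,v,k)$. Passing to the limit gives $H\in\Sigma(\theta,v,k)$, a contradiction.

Choose finitely many continuous real functions $\chi_l$ on $[0,1]$, with supports of diameter less than $\eta$, such that $\sum\chi_l^2=1$. Put
\[ \omega_i(H)=\textstyle\sum_l\chi_l(r(H)_i)\,\chi_l(H_i). \]
If the triangulation is fine enough, this is near $1$, and so is invertible. If $\theta_i$ is clear of $H_i$, it takes $H_i[\theta_i]$ into $r(H)_i[\theta_i]$, and likewise for their orthogonal complements. So $\omega(H)H[\theta]=r(H)[\theta]$.
\end{proof}

\section{A fixed point argument}\label{S.fixed}

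\begin{proposition}\label{P.order}
If $E^p$ embeds in $E^q$ in $\cB$, then $p\leq q$ in $M$.
\end{proposition}

\begin{proof}
Take the data of Lemma~\ref{L.homotopy}, and number the slots of $J_0$ as $1,\dots,n$ in order of creation. All families of subspaces will be zero at the other slots. If $i$ is double, write its relation as $a_i=a_i'$. If it is single, write $Y_i$ for $Y_\beta$. We shall construct a self-map of a convex set, depending on $\tau$, and attach an element of $M$ to each fixed point. That element will be $q$ when $\tau=0$, will be $\geq p$ when $\tau=1$, and will be locally constant.

\smallskip
{\em Step 1: Spare copies.}
In \eqref{d.inout}, write $Y_\beta^{2m}=Y_\beta\otimes O_\beta$ with $O_\beta=\C^{2m}$, and let $O_\beta^+$ be spanned by the first $m$ basis vectors. Let $O_i$ and $O_i^+$ be the sums of these spaces over the walls at $i$, and $P_i$ the orthogonal projection of $O_i$ onto $O_i^+$.

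For $i=n,\dots,1$ in turn, let $W_i$ be the space that $\Xout$ now has at $i$, with the summand $O_i$ left out. Then, if $i$ is single, add a summand $Y_i\otimes W_i$ to $T$, and let the homotopy act on it as the identity. This does not change the spaces at the slots $i+1,\dots,n$. In the end
\[ \Xout_i=W_i\oplus W_i\oplus O_i\quad(i\text{ single}),\qquad\Xout_i=W_i\oplus O_i\quad(i\text{ double}). \]
We call the second $W_i$ the spare copy. All these direct sums are taken to be orthogonal.

The objects $X_\beta$, $X^\circ_\beta$ and $Y_\beta$ have the same spaces at all slots other than that of $\beta$. Match $X_\beta^m$ with $Y_\beta\otimes O_\beta^+$, match $(X_\beta^\circ)^m$ with $Y_\beta\otimes(O_\beta^+)^\perp$, and identify the space at $i$ of the accompanying summand $G_i^m$ with $O_\beta^+$. Then $\Xin_i$ is given by the same formulas as $\Xout_i$, with $O_i^+$ in place of $O_i$.

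Let $Z=T\oplus\bigoplus_{i\text{ single}}Y_i\otimes O_i$. Given subspaces $\nu_i\subseteq W_i$, put $\tilde\nu_i=\nu_i\oplus\nu_i\oplus O_i^+$ for $i$ single, and $\tilde\nu_i=\nu_i$ for $i$ double. Let $D^\delta(\nu)=d^\delta_Z(\tilde\nu)$. Let $\nu^{\rm in}$ be the family in $\Xin$ obtained from $\tilde\nu$ by adding $O_i^+$ at the double slots. A vector of $Y_i\otimes O_i$ is sent into $O_i^+$ by all arrows ending at $i$ exactly when it lies in $X_\beta^m\oplus(X_\beta^\circ)^m$. Hence
\begin{equation}\label{d.input}
d^0_{\Xin}(\nu^{\rm in})\ =\ D^0(\nu)+b+m\textstyle\sum_{i\text{ double}}(a_i+a_i'),
\end{equation}
where $b=m\sum_i\sum_{\beta\text{ at }i}b_i$.

Let $X^{(i)}$ be obtained from $\Xout$ by deleting the summands $Y_\beta\otimes O_\beta$ belonging to double slots $>i$. So $X^{(n)}=\Xout$ and $X^{(0)}=Z\oplus E^{q+b}$.

\smallskip
{\em Step 2: Constants.}
Take an integer $L>1+2\max\dim(W_i\oplus O_i)$, and put $\Theta=\{1/L,\dots,(L-1)/L\}$ and $\eta=1/(3L)$. Lemma~\ref{L.collapse} gives us a map $\omega$ and a number $\delta_0\in(0,1)$. For $i=1,\dots,n$ in turn, we now choose maps from Lemma~\ref{L.swap}, and then $\delta_i\in(0,1)$.

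Suppose $i$ is single. Choose $\rho_i$ and $s_i$ for $W_i\oplus O_i$, with $\gamma$ small compared with $\delta_{i-1}$. Given $K\in\cH(W_i\oplus O_i)$, $H\in\cH$, and a unitary operator $u$ on $W_i\oplus O_i$, put
\begin{equation}\label{d.h}
h\ =\ u^{-1}\,s_i(K)\,(\omega_i(H)^{-1}\oplus1)\ \in\ \GL(W_i\oplus O_i).
\end{equation}
Let $h$ act on $X^{(i)}=X^{(i-1)}$ through the summand $Y_i\otimes(W_i\oplus O_i)$, in which $W_i$ is the spare copy. These automorphisms form a compact set, and they act trivially at the slots $>i$.

Let $\theta$ be clear of $K$ and $\rho_i(K)$. Let $\mu$ be any family of subspaces with
\[ \mu_i=\{(w,w',o)\mid(w,o)\in U,\ w'\in\omega_i(H)\,\rho_i(K)[\theta]\},\qquad\dist(U,K[\theta])\leq\delta_i. \]
Replace $U$ by $K[\theta]$ using \eqref{d.move}, apply $h$ using \eqref{d.aut}, and then use Lemma~\ref{L.swap} and \eqref{d.move}. We see that $\delta_i$ can be chosen so small that, for all such data,
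\begin{equation}\label{d.single}
d^{\delta_i}_{X^{(i)}}(\mu)\ \leq\ d^{\delta_{i-1}}_{X^{(i-1)}}(\mu'),
\end{equation}
where $\mu'_i=\rho_i(K)[\theta]\oplus u^{-1}K[\theta]$, and $\mu'_j=h\mu_j$ for $j\neq i$.

Suppose $i$ is double, with walls $\beta$ and $\beta'$ given by $a_i$ and $a_i'$. Here $Y_\beta$ is zero at all other slots. With the standard inner products,
\[ d^\delta_{Y_\beta\otimes W}(\nu)=(\dim\nu)\,a_i\qquad\text{for all spaces $\nu\subseteq W$ and all $\delta<1$,} \]
and similarly for $\beta'$. This lets us remove a summand $Y_\beta\otimes O_\beta$ when the space at $i$ is $W\oplus O_\beta$ and the subspace there is $K[\theta]$. First add a summand $Y_\beta\otimes W$ with the subspace $\rho(K)[\theta]$. Then apply $s(K)$ and Lemma~\ref{L.swap} as above. Finally split off $Y_\beta\otimes(W\oplus O_\beta)$, which now carries $K[\theta]$. We are left with the subspace $\rho(K)[\theta]$ of $W$, and a term $(\dim K[\theta]-\dim\rho(K)[\theta])\,a_i$.

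We do this first for $\beta'$ and then for $\beta$, choosing the precisions in the opposite order. So $K\in\cH(W_i\oplus O_i)$ determines, continuously, $K'\in\cH(W_i\oplus O_\beta)$ and then an element of $\cH(W_i)$, which we again call $\rho_i(K)$. For small $\delta_i$, if $\theta$ is clear of all three operators and $\dist(\mu_i,K[\theta])\leq\delta_i$, we get
\begin{equation}\label{d.double}
d^{\delta_i}_{X^{(i)}}(\mu)\ \leq\ d^{\delta_{i-1}}_{X^{(i-1)}}(\mu')+k\,a_i+k'a_i'.
\end{equation}
Here $\mu'_i=\rho_i(K)[\theta]$, the other subspaces are unchanged, and
\[ k=\dim K'[\theta]-\dim\rho_i(K)[\theta],\qquad k'=\dim K[\theta]-\dim K'[\theta]. \]

None of the choices so far depends on $t$. We now fix $t$ so that $Ct\leq\delta_n$ in \eqref{d.start}.

\smallskip
{\em Step 3: A self-map of $\cH$.}
At the slot $i$, the map $\varphi^\tau_t$ is the identity on the spare copy, if any, and on the rest is an injection $W_i\oplus O_i^+\to W_i\oplus O_i$. Extend this to $g_i(\tau)\in\GL(W_i\oplus O_i)$, continuously in $\tau$. By Lemma~\ref{L.homotopy}(i), we can arrange that $g_i(0)$ preserve $W_i$ and each $O_\beta$.

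For $(\tau,H)\in[0,1]\times\cH$, we define operators $u_i$, $K_i$, $h_i$ for $i=n,\dots,1$. Put
\[ \hat g_i\ =\ h_{i+1}\cdots h_n\ g_i(\tau)\ (\omega_i(H)\oplus1)\ \in\ \GL(W_i\oplus O_i), \]
where each $h_j$ stands for its action at the slot $i$. (That action is trivial on $O_i$ and on the spare copy at $i$.) This is continuous in $(\tau,H)$, so has compact range. Apply Lemma~\ref{L.unitary} to that range, with $\gamma=\delta_i$, and put
\[ u_i=u(\hat g_i,\,H_i\oplus P_i),\qquad K_i=u_i\,(H_i\oplus P_i)\,u_i^{-1}. \]
If $i$ is single, define $h_i$ by \eqref{d.h}, using $u_i$ and $K_i$. If $i$ is double, let $h_i=1$. We obtain a continuous map
\[ \Psi:[0,1]\times\cH\to\cH,\qquad\Psi(\tau,H)=(\rho_i(K_i))_i. \]
Let $\Phi$ be the compact set of pairs with $\Psi(\tau,H)=H$.

\smallskip
{\em Step 4: The inequality at a fixed point.}
Let $(\tau,H)\in\Phi$. Call $\theta_i\in\Theta$ {\em usable} if it is clear of $H_i$ and, when $i$ is double, of $K'_i$. It is then also clear of $K_i$, whose only other eigenvalues are $0$ and $1$. Each eigenvalue lies within $\eta$ of at most one point of $\Theta$. So by the choice of $L$ there is a $\theta_i$ that is usable, and remains so throughout a neighborhood of $(\tau,H)$.

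Choose any usable $\theta_1,\dots,\theta_n$, independently of one another, and let $\nu=\omega(H)H[\theta]$. Apply \eqref{d.start} to $\nu^{\rm in}$, and then \eqref{d.single} or \eqref{d.double} for $i=n,\dots,1$. When we come to the slot $i$, the subspace of $W_i\oplus O_i$ is
\[ \hat g_i\,(H_i[\theta_i]\oplus O_i^+), \]
which is within $\delta_i$ of $K_i[\theta_i]$. If $i$ is single, the spare copy still carries $\omega_i(H)H_i[\theta_i]$, and $H_i=\rho_i(K_i)$. So the hypotheses of these inequalities hold. After this step the subspace at $i$ is $H_i[\theta_i]\oplus H_i[\theta_i]\oplus O_i^+$ if $i$ is single, and $H_i[\theta_i]$ if $i$ is double, and the later steps leave it alone. With \eqref{d.input}, this gives
\[ D^0(\omega(H)H[\theta])+b+m\textstyle\sum(a_i+a'_i)\ \leq\ D^{\delta_0}(H[\theta])+q+b+\sum(k_ia_i+k'_ia'_i), \]
the sums being over the double slots. The integers $k_i$ and $k_i'$ depend on $\theta_i$, but not on the other $\theta_j$, and $k_i+k_i'=\dim O_i^+=2m$. By Lemma~\ref{L.collapse}, we conclude that
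\begin{equation}\label{d.c}
c(\theta)\ :=\ q+\textstyle\sum_{i\text{ double}}(k_i-m)(a_i-a_i')\quad\text{has no negative component.}
\end{equation}
If $\tau=1$, the second inequality of \eqref{d.start} shows in the same way that $c(\theta)\geq p$ componentwise. If $\tau=0$ and $i$ is double, then $\hat g_i$, $u_i$ and $K_i$ preserve $W_i$ and each $O_\beta$. Then $K_i'$ and $\rho_i(K_i)$ are restrictions of $K_i$, so $k_i=m$. Thus $c(\theta)=q$ when $\tau=0$.

\smallskip
{\em Step 5: Conclusion.}
Changing one $\theta_i$ to another usable value changes $c(\theta)$ by a multiple of $a_i-a'_i$, or not at all. By \eqref{d.c} and \eqref{d.multiple}, the element of $M$ represented by $c(\theta)$ therefore depends only on $(\tau,H)$. It is locally constant on $\Phi$, since the dimensions defining the $k_i$ are.

We finish with the usual proof of Browder's continuation theorem \cite{FB}. Let $\Phi_0\subseteq\Phi$ be the set where this element is $q$, and $\Phi_1$ the rest of $\Phi$. Both are closed. Choose a continuous $\chi:[0,1]\times\cH\to[0,1]$ equal to $1$ on $\Phi_0$ and to $0$ on $\Phi_1$. By Brouwer's theorem, $(\chi,\Psi)$ has a fixed point $(\tau,H)$, which must lie in $\Phi$. It cannot lie in $\Phi_1$, for then $\tau=0$. So it lies in $\Phi_0$, and $\tau=1$. Hence $p\leq q$ in $M$.
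\end{proof}

\section{Making a given element large}\label{S.insert}

To get simple rings, we need homomorphisms that take a given nonzero element to one that generates the unit ideal. The idea is that finitely many vectors and functionals suffice to witness that an element is nonzero, and these can be installed on a few copies of any object. (Compare the residual finite-dimensionality of free regular algebras, proved in \cite{GMM}.)

\begin{lemma}\label{L.insert}
Let $x$ be a nonzero endomorphism of a pure object of $\cB$. Then there exist a finite set $\mathcal R_0$ of relations, a finite set $I_0$ of generators including all that occur in $\mathcal R_0$, and an integer $\lambda_0\geq1$, with the following property.

Let $\cC$ be a $\C$-linear abelian category in which short exact sequences split, and let $A$ and $N_v$ $(v\in I)$ be objects of $\cC$, with $N^a\cong N^{a'}$ for every relation. Suppose that
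\[ N_v=F_v\oplus A^{\lambda(v)},\quad\lambda(v)\geq\lambda_0\qquad(v\in I_0). \]
Extend $\lambda$ additively to words. Suppose that each relation in $\mathcal R_0$, written so that $\lambda(a)\geq\lambda(a')$, satisfies
\begin{equation}\label{d.strong}
F^a\oplus A^{\lambda(a)-\lambda(a')}\ \cong\ F^{a'}.
\end{equation}
Then there is an exact functor $N:\cB\to\cC$ with $N(E^v)=N_v$, such that $A$ embeds in the image of $N(x)$.
\end{lemma}

\begin{proof}
The functor $\Lambda=\Hom_\cB(\im x,-)$, with values in vector spaces, is exact by Lemma~\ref{L.split}. So it is described by \eqref{d.model}. Write $\im x$ as the image of a morphism $\beta_0$ from some $X\in\cK$ to our pure object, and choose $y_0\in\Lambda(X)$ with $\beta_0y_0\neq0$. Take a finite set $J_0$ of slots that contains those where $X$ is nonzero, and, with each slot, those where the domains of its walls are nonzero.

For $i\in J_0$ we construct finite-dimensional spaces $L_i\subseteq\Lambda_i$ of vectors, and $\Xi_i$ of functionals on $\Lambda(B_i)$ vanishing on $\Lambda_i$. We begin by putting in $L_j$ the components of $f_jy_0\in X_j\otimes\Lambda_j$. Then we go through $J_0$ in reverse order of creation. On reaching $i$, we do two things for each wall $\beta$ at $i$, using the fact that $\Lambda(B_i)=\Lambda_i\oplus\im\Lambda(\beta)$.

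First, we choose finitely many $y\in\Lambda(X_\beta)$ such that no nonzero member of $\Xi_i$ kills all the $\beta y$. We add the components of the $f_jy$ to $L_j$.

Second, we choose finitely many functionals $\xi$ that vanish on $\im\Lambda(\beta)$ and separate the points of $L_i$. Each $\xi\beta$ is a functional on $\Lambda(\overline X_\beta)$ vanishing on $\Lambda(X_\beta)$. So by \eqref{d.model} we can write
\begin{equation}\label{d.zeta}
\xi\beta\ =\ \textstyle\sum_j\zeta_jf_j,
\end{equation}
where $\zeta_j$ is a functional on $(X_\beta)_j\otimes\Lambda(B_j)$ vanishing on $(X_\beta)_j\otimes\Lambda_j$. We add the components of $\zeta_j$ to $\Xi_j$. Both steps affect only slots $j$ created before $i$.

Let $\mathcal R_0$ be the set of relations of the double slots in $J_0$, and $I_0$ the set of generators involved in any of the above. For $v\in I_0$, let $\Lambda^0_v\subseteq\Lambda_v$ be the span of the components of all the chosen vectors. Thus $L_i\subseteq(\Lambda^0)^{b_i}$. Let $\lambda_0$ exceed the dimensions of all the $\Lambda_v^0$ and all the $(\Lambda^0)^{b_i}$.

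Now let $\cC$, $A$, $F_v$, $\lambda$ be given. Choose spaces $D_v=\Lambda_v^0\oplus\Lambda_v^1$ of dimensions $\lambda(v)$, and write $N_v=F_v\oplus(D_v\otimes A)$. Our vectors define morphisms from $A$. Our functionals, restricted to the $\Lambda^0_v$ and extended by zero on the $\Lambda_v^1$ and the $F_v$, define morphisms to $A$, and \eqref{d.zeta} remains true of these. Let $U_i\subseteq N(B_i)$ be the intersection of the kernels of the members of $\Xi_i$. It contains $L_i\otimes A$. We choose the $N_i$ in order of creation, so that
\begin{equation}\label{d.between}
L_i\otimes A\ \subseteq\ N_i\ \subseteq\ U_i\qquad(i\in J_0).
\end{equation}
At slots outside $J_0$ we choose them as in \S\ref{S.B}.

Let $i\in J_0$ be single, and put $Q=\im N(\beta)$. By \eqref{d.between} for the earlier slots, $Q$ contains the images of the $\beta y$, and by \eqref{d.zeta} it is killed by the $\xi$. Hence $Q+U_i=N(B_i)$ and $Q\cap(L_i\otimes A)=0$. Take for $N_i$ a complement of $Q\cap U_i$ in $U_i$ that contains $L_i\otimes A$.

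Let $i\in J_0$ be double, with $\lambda(a)\geq\lambda(a')$. Since $\lambda(a')\geq\lambda_0$, we can write $D^a=D'\oplus D''$, where $(\Lambda^0)^a\subseteq D'$, $D''\subseteq(\Lambda^1)^a$ and $\dim D'=\lambda(a')$. Let $U$ be the common kernel of $\Xi_i$ in $D'\oplus D^{a'}$. Each of $D'$ and $D^{a'}$ meets $L_i$ in zero, and together with $U$ spans the whole space. So in the Grassmannian of $\lambda(a')$-dimensional subspaces between $L_i$ and $U$, the complements of $D'$ form a nonempty Zariski-open set, as do the complements of $D^{a'}$. Choose $G$ in both sets. Take for $N_i$ the sum of $G\otimes A$ and the graph of an isomorphism $F^a\oplus(D''\otimes A)\cong F^{a'}$, which exists by \eqref{d.strong}. This is complementary to both $N^a$ and $N^{a'}$, and satisfies \eqref{d.between}.

By \eqref{d.between}, $y_0$ defines a morphism $A\to N(X)$. Its composite with $N(\beta_0)$ is given by the nonzero vector $\beta_0y_0$, and so is a monomorphism into $\im N(x)$.
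\end{proof}

Our rings are uncountable, and we can deal with only one element at a time. So we pass to countable subrings.

\begin{lemma}\label{L.limit}
Suppose nonzero regular rings $S_1\to S_2\to\cdots$ are being constructed recursively, and that for any nonzero $x\in S_k$, the next map can be chosen so that the image of $x$ generates $S_{k+1}$ as a two-sided ideal. Then one can choose these maps, and countable regular subrings $R_k\subseteq S_k$, each carried into the next, so that $\varinjlim R_k$ is a simple regular ring. Moreover, $R_k$ can be made to contain any countable subset of $S_k$, specified after the earlier choices have been made.
\end{lemma}

\begin{proof}
Every countable subset of a regular ring lies in a countable regular subring. By a diagonal enumeration, we can select at each step an element $x_k\in R_k$, so that every element of every $R_j$ has some $x_k$ as its image. If $x_k\neq0$, choose the next map for $x_k$, and include in $R_{k+1}$ the finitely many elements needed to express $1$ as a member of the ideal generated by its image. If $x_k=0$, choose the next map for $x=1$.
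\end{proof}

We recall that for an object $U$ of $\cB$, the functor $\Hom(U,-)$ is an equivalence from the direct summands of finite powers of $U$ to the finitely generated projective right $\End(U)$-modules. An endomorphism generates the unit ideal if $U$ is a direct summand of a finite power of its image.

\section{Simple regular rings from simple monoids \dots}\label{S.embed}

A commutative monoid has {\em refinement} if whenever $x_1+x_2=y_1+y_2$, there are $z_{jk}$ with $x_j=z_{j1}+z_{j2}$ and $y_k=z_{1k}+z_{2k}$. By a theorem of Wehrung \cite[Corollary~2.7]{FW}, every simple conical commutative monoid embeds in a simple conical refinement monoid, in such a way that no new inequalities arise among its elements.

In such a monoid, an element $\leq ky$ is a sum of $k$ elements $\leq y$. So any finitely many nonzero elements have a nonzero common lower bound. If some nonzero element is not a sum of two nonzero elements, the same remark and refinement show that the monoid is isomorphic to $\N$.

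The next lemma provides room for the copies of $A$ in Lemma~\ref{L.insert}.

\begin{lemma}\label{L.room}
Let $M$ be a simple conical refinement monoid, not isomorphic to $\N$, presented as in \eqref{d.pres} with all generators nonzero. Let $\mathcal R_0$ be a finite set of relations, $I_0$ a finite set of generators including those in $\mathcal R_0$, and $\lambda_0\geq1$. Write $|a|$ for the length of a word. Then there are elements $z\neq0$ and $y(v)$ $(v\in I_0)$ of $M$ such that, with $w=\lambda_0z$ and $y$ extended additively,
\[ v=y(v)+w\quad(v\in I_0),\qquad y(a)+(|a|-|a'|)\,w=y(a'), \]
the latter for each relation in $\mathcal R_0$, written so that $|a|\geq|a'|$.
\end{lemma}

\begin{proof}
Start with any $w\neq0$ and $y(v)$ such that $v=y(v)+w$. For a given relation, and $0\leq j\leq|a'|$, consider the equation
\begin{equation}\label{d.Sj}
y(a)+(|a|-|a'|+j)\,w\ =\ y(a')+j\,w.
\end{equation}
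It holds for $j=|a'|$. If $w=r+w'$ with $w'\neq0$, we may {\em shrink} $w$, replacing it by $w'$ and each $y(v)$ by $y(v)+r$. This preserves all equations \eqref{d.Sj}, as one sees by adding $(|a'|-j)r$ to both sides.

Now observe that if $x+w=x'+w$, then $w=r+w'$ for some $r$ and some $w'\neq0$ with $x+r=x'+r$. Indeed, refinement gives $x=d+e$, $x'=d+e'$ and $w=e'+r=e+r$, so that $x+r=d+w=x'+r$. Take for $w'$ whichever of $e$, $e'$ is nonzero. If both are zero, then $x=x'$, and we use instead $r=0$ and $w'=w$.

Apply this observation to \eqref{d.Sj} with $j\geq1$, and add $(|a'|-j)r$ to both sides of the result. We find that after shrinking, \eqref{d.Sj} holds with $j-1$ in place of $j$. So after finitely many shrinkings it holds with $j=0$ for every relation in $\mathcal R_0$. Finally, write $w$ as a sum of $\lambda_0$ nonzero elements, let $z$ be a nonzero common lower bound for these, and shrink $w$ to $\lambda_0z$.
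\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.embed}]
By Wehrung's theorem we may assume that $M$ has refinement. We can keep it countable, by passing to a submonoid closed under a choice of witnesses for refinement and simplicity. If it is $\N$, we replace it by the nonnegative rationals. Present $M$ as in Lemma~\ref{L.room}, form $\cB$, and put $S=\End_\cB(E^u)$. By Lemma~\ref{L.split} and Proposition~\ref{P.order}, $S$ is a nonzero regular ring, and $p\mapsto E^p$ gives a homomorphism $\iota_S:M\to V(S)$ such that $\iota_S(p)\leq\iota_S(q)$ only if $p\leq q$.

Given a nonzero $x\in S$, take $\mathcal R_0$, $I_0$ and $\lambda_0$ from Lemma~\ref{L.insert}, and then $z$ and $y(v)$ from Lemma~\ref{L.room}. The hypotheses of Lemma~\ref{L.insert} hold with
\[ \cC=\cB,\qquad N_v\cong E^v,\qquad A=E^z,\qquad F_v=E^{y(v)},\qquad\lambda(v)=\lambda_0. \]
The resulting functor takes each $E^p$ to an isomorphic object. So it induces a unital endomorphism $\sigma$ of $S$, whose action on $V(S)$ fixes $\iota_S(M)$ elementwise. Since $u$ is $\leq$ a multiple of $z$, the element $\sigma(x)$ generates the unit ideal.

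Apply Lemma~\ref{L.limit} with all $S_k=S$, using these endomorphisms. Take $R_1$ to contain the entries of idempotent matrices representing the $\iota_S(p)$, and of matrices implementing the countably many relations among them. Then $\iota_S$ lifts to a homomorphism $M\to V(R_1)$ taking $u$ to $[R_1]$. This gives $\iota:M\to V(R)$, where $R=\varinjlim R_k$. An inequality $\iota(p)\leq\iota(q)$ must already hold over some $R_k$, and hence over $S_k$. There it reads $\iota_S(p)\leq\iota_S(q)$, so $p\leq q$.
\end{proof}

\section{\dots and with prescribed stable rank}\label{S.sr}

Theorem~\ref{T.embed} can force the stable rank to be large, but gives no upper bound. To get one, we shall at each step add a finite-dimensional representation as a direct summand, in the manner of the point evaluations of \cite{KG_C} and \cite{JV}. The new summand will be just big enough to shorten unimodular rows of length $n+1$, but too small to remove the obstruction at length $n$.

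\begin{proof}[Proof of Theorem~\ref{T.sr}]
We construct finite presentations satisfying \eqref{d.pres}, with monoids $M_k$ and categories $\cB_k$. Each will come with words $u_k\neq0$, $p_k$, $q_k$, and a homomorphism $\ell_k:M_k\to\N$ that is positive on all generators, such that
\begin{equation}\label{d.keep}
p_k\not\leq q_k\ \text{ in }M_k,\qquad\ell_k(q_k)<(n-1)\,\ell_k(u_k).
\end{equation}
We put $S_k=\End_{\cB_k}(E^{u_k})$.

Let $M_1$ have generators $u_1$, $p_1$, $q_1$, $c$, and relations
\[ 2p_1=u_1,\qquad(n-1)u_1+p_1=c,\qquad u_1+q_1=c. \]
Let $\ell_1$ take these generators to $2$, $1$, $2n-3$, $2n-1$. No relation can be applied to the word $q_1$, so \eqref{d.keep} holds.

Suppose we have reached stage $k$, and are given a nonzero $x\in S_k$. Let $\lambda$ be a large multiple of $\ell_k$, and apply Lemma~\ref{L.insert} in the category of finite-dimensional vector spaces, with $A=\C$ and $F_v=0$. We get an exact functor $\Lambda$ with $\dim\Lambda(E^v)=\lambda(v)$ and $\Lambda(x)\neq0$. (Since $x$ was arbitrary, $S_k$ embeds in a product of matrix algebras, and so is stably finite.) Adjoin two generators $y$, $z$ and the relation
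\begin{equation}\label{d.new}
u_k+y\ =\ (n-1)\,\lambda(u_k)\,z,
\end{equation}
and put
\[ u_{k+1}=u_k+\lambda(u_k)z,\qquad p_{k+1}=p_k+\lambda(p_k)z,\qquad q_{k+1}=q_k+\lambda(q_k)z. \]
Extend $\ell_k$ to $\ell_{k+1}$ by giving $z$ a value so large that \eqref{d.new} gives $y$ a positive one. Then $\ell_{k+1}(q_{k+1})/\ell_{k+1}(u_{k+1})=\ell_k(q_k)/\ell_k(u_k)$.

The word $q_{k+1}$ contains no $y$, and fewer than $(n-1)\lambda(u_k)$ copies of $z$. The old relations do not change these two counts, so \eqref{d.new} can never be applied in rewriting that word. Hence $p_{k+1}\leq q_{k+1}$ would imply $p_k\leq q_k$. So \eqref{d.keep} holds for $k+1$.

By \S\ref{S.B}, there is an exact functor $\cB_k\to\cB_{k+1}$ taking each $E^v$ to $E^v$. Its direct sum with $\Lambda(-)\otimes E^z$ takes $E^{u_k}$, $E^{p_k}$, $E^{q_k}$ to $E^{u_{k+1}}$, $E^{p_{k+1}}$, $E^{q_{k+1}}$. This defines our map $S_k\to S_{k+1}$. By \eqref{d.new}, $u_{k+1}$ is $\leq$ a multiple of $z$, so the image of $x$ generates the unit ideal.

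I claim that whenever $a_1S_k+\dots+a_nS_k+bS_k=S_k$, the images of these elements satisfy $\sum(a_j+by_j)S_{k+1}=S_{k+1}$ for some $y_j\in S_{k+1}$. Write $E^{u_{k+1}}=U_0\oplus U_1$, with $U_0=E^{u_k}$ and $U_1=(E^z)^{\lambda(u_k)}$. The images of the row $(a_1,\dots,a_n)$ and of $b$ are direct sums of maps
\[ \alpha_j:U_j^n\to U_j,\qquad b_j:U_j\to U_j,\qquad\text{with }\ \im\alpha_j+\im b_j=U_j\quad(j=0,1). \]
For $j=1$ these are scalar matrices. So there is a scalar matrix $\psi_1:U_1^n\to U_1$ such that $\alpha_1+b_1\psi_1$ is surjective. Its kernel is a direct summand isomorphic to $(E^z)^{(n-1)\lambda(u_k)}$. By \eqref{d.new}, there is a map $\psi_0:U_1^n\to U_0$ taking this kernel onto $U_0$. Define $\psi:(U_0\oplus U_1)^n\to U_0\oplus U_1$ to be zero on $U_0^n$, and $(\psi_0,\psi_1)$ on $U_1^n$. The image of $(\alpha_0\oplus\alpha_1)+(b_0\oplus b_1)\psi$ contains $\im\alpha_0+\im b_0=U_0$, and projects onto $U_1$. So this map is a split epimorphism, which proves the claim.

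Now apply Lemma~\ref{L.limit}. Make $R_{k+1}$ contain the elements that the claim provides for the countably many unimodular rows of length $n+1$ over $R_k$, together with right inverses of the shortened rows. Make $R_1$ large enough to have finitely generated projective modules $P$ and $Q$, corresponding over $S_1$ to $E^{p_1}$ and $E^{q_1}$, with $R_1^{n-1}\oplus P\cong R_1\oplus Q$. Then $R=\varinjlim R_k$ is countable, simple, regular and stably finite, and has stable rank at most $n$.

Write $P$ and $Q$ also for the induced $R$-modules. If $P$ were a direct summand of $Q$, this would already be so over some $S_k$, contrary to \eqref{d.keep} and Proposition~\ref{P.order}. On the other hand, we have a surjection $(\alpha,\beta):R^{n-1}\oplus P\to R$ with kernel $Q$. Suppose $R$ had stable rank at most $n-1$. Write $1=\alpha(r)+\beta(w)$, and apply the stable rank condition to the row $\alpha$ and the element $\beta(w)$. We get $\psi:R^{n-1}\to P$ with $\alpha+\beta\psi$ surjective. After composing with an automorphism of $R^{n-1}\oplus P$, we may thus assume that $\alpha$ is surjective. But then $Q\cong\ker\alpha\oplus P$, a contradiction. So the stable rank is exactly $n$.
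\end{proof}

\section{Two questions}\label{S.questions}

In view of the result of \cite{GM} mentioned in \S\ref{S.bkgd}, the rings of Theorem~\ref{T.sr} cannot be algebras over an uncountable field. So the passage from the $\C$-algebras $S_k$ to subrings was more than a convenience. The complex numbers were nevertheless essential to the proof of Proposition~\ref{P.order}, and all our rings have characteristic zero.

\begin{question}
Do Theorems~\ref{T.sr} and~\ref{T.embed} hold for algebras over a finite field?
\end{question}

We have also not determined the whole monoid $V(R)$ in Theorem~\ref{T.embed}. That theorem shows that no inequality among the elements of $M$ stands in the way of a positive answer to the following case of the realization problem \cite{ABCPV}.

\begin{question}
Is every countable simple conical refinement monoid isomorphic to $V(R)$ for some simple regular ring $R$?
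\end{question}

\end{document}
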